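\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{example}[thm]{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\vol}{\operatorname{Vol}}
\newcommand{\ve}{\varepsilon}
\newcommand{\vs}{\varsigma}
\numberwithin{equation}{section}

\begin{document}

\title[Connectedness of the Space of Vacuum Initial Data]{Connectedness of the Space of Asymptotically Flat Vacuum Initial Data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A theorem of Marques asserts that the maximal asymptotically flat solutions of the vacuum Einstein constraint equations on $\R^3$ form a path-connected space. In this paper the assumption of maximality is removed. More precisely, every asymptotically flat vacuum initial data set on $\R^3$, with or without apparent horizons, is deformed through such data to a flat slice of Minkowski space. Connectedness also holds on the complement of a point in any closed orientable 3-manifold admitting positive scalar curvature. The proof realizes the data as a graph in a static spacetime over a Jang deformation, and shows that this graph can be flattened without violating the dominant energy condition. In addition, we prove that on a closed orientable 3-manifold admitting positive scalar curvature, the space of initial data satisfying the strict dominant energy condition is path-connected.
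\end{abstract}

\maketitle

\section{Introduction}\label{sec1}

An initial data set on a 3-manifold consists of a Riemannian metric $g$ and a symmetric 2-tensor $k$. Its energy and momentum densities are given, in suitable units, by
\begin{equation}
2\mu=R_g+(\Tr_gk)^2-|k|_g^2,\qquad J=\dv_g\left(k-(\Tr_gk)g\right).
\end{equation}
The data are \textit{vacuum} if $\mu=0$ and $J=0$, \textit{maximal} if $\Tr_gk=0$, and \textit{umbilic} if $k$ is a function times $g$. The dominant energy condition is $\mu\geq|J|_g$, and it is called strict if $\mu>|J|_g$ everywhere. All data in this paper are smooth.

Throughout, $N$ denotes a closed connected orientable 3-manifold. Fix coordinates $y$ centered at a point $o\in N$, set $M=N\setminus\{o\}$, and use $x=y/|y|^2$ as coordinates on the end of $M$. Thus $M=\R^3$ when $N=S^3$. Let $\mathcal A_q$ be the space of \textit{asymptotically flat} data on $M$ of order $q$, meaning that for every multi-index $\alpha$
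\begin{equation}\label{decay}
|\partial^\alpha(g_{ij}-\delta_{ij})|\leq C_\alpha|x|^{-q-|\alpha|},\qquad
|\partial^\alpha k_{ij}|\leq C_\alpha|x|^{-1-q-|\alpha|}.
\end{equation}
Its topology is that of smooth convergence on compact sets together with the weighted supremum norms in \eqref{decay}. The vacuum data form a subset $\mathcal V_q\subset\mathcal A_q$, the phase space of an isolated gravitational system.

The phase space is locally well understood, and in a Sobolev topology it is a Hilbert manifold by work of Bartnik \cite{Bartnik2}. Globally, the first question is whether it is connected, that is, whether every isolated gravitational field on $\R^3$ can be continuously switched off. For maximal data the constraints imply $R_g\geq0$, and the conformal method reduces this to a question about scalar curvature. Smith and Weinstein \cite{SmithWeinstein} treated metrics admitting a quasiconvex foliation. Marques \cite{Marques} then used Ricci flow with surgery to prove that the space of maximal vacuum data on $\R^3$ is path-connected. Hirsch and Lesourd \cite{HirschLesourd} extended this approach to manifolds with boundary, and Bamler and Kleiner \cite{BamlerKleiner} proved that the space of positive scalar curvature metrics on a closed orientable 3-manifold is empty or contractible. Without maximality the scalar curvature has no sign, the conformal method is not known to parametrize the solutions, and the development of the data need not contain a maximal slice. To our knowledge the general case has remained open. The purpose of this paper is to settle it.

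\begin{thm}\label{main}
Suppose that $N$ admits a metric of positive scalar curvature, and let $\frac12<q\leq1$. Then $\mathcal V_q$ is path-connected. In particular, every asymptotically flat vacuum initial data set on $\R^3$ can be joined to $(\delta,0)$ by a continuous path of asymptotically flat vacuum initial data.
\end{thm}

This is deduced from a result for closed manifolds. Let $\mathcal I(N)$ be the space of data on $N$ satisfying the strict dominant energy condition, with the $C^\infty$ topology. For each metric $g$ it contains $(g,\pm\lambda g)$ when the constant $\lambda$ is large. Linear interpolation shows that these expanding and contracting data determine two path components $\mathcal C_+$ and $\mathcal C_-$. They coincide if $N$ admits positive scalar curvature. Gl\"ockle \cite{Glockle1,Glockle2} studied spaces of this kind with index theory, and showed that $\mathcal C_+\neq\mathcal C_-$ for enlargeable spin manifolds. The next theorem bounds the number of components from above.

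\begin{thm}\label{closed}
If the prime decomposition of $N$ has at most one aspherical summand, then $\mathcal I(N)=\mathcal C_+\cup\mathcal C_-$. If $N$ admits a metric of positive scalar curvature, then $\mathcal I(N)$ is path-connected.
\end{thm}

The main tool is the following version of Jang's equation \cite{Jang,SchoenYau}, in which $\gamma=g+df^2$ is the Jang metric and $\tau>0$ is a constant:
\begin{equation}\label{jang}
\gamma^{ij}\left(\nabla^g_{ij}f-\sqrt{1+|\nabla f|_g^2}\;k_{ij}\right)=\tau f.
\end{equation}
We show that the Jang deformation, which is ordinarily a discontinuous replacement of the data, can be reached along a path that respects the energy condition.

\begin{thm}\label{flatten}
Let $(g,k)\in\mathcal I(N)$, let $\delta_0=\min(\mu-|J|_g)$, and let $0<\tau<\delta_0$. Then \eqref{jang} has a smooth solution $f$. With $\beta=-\tau f$, there is a smooth function $\psi>0$ such that
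\begin{equation}\label{spectral}
R_\gamma-4\psi^{-1}\Delta_\gamma\psi+\beta^2\geq2\delta_0,
\end{equation}
and $(g,k)$ is joined within $\mathcal I(N)$ to the umbilic data $\left(\psi^2\gamma,\frac12\beta\psi\gamma\right)$.
\end{thm}

We do not treat higher homotopy groups, and the paths we construct carry no control on the mass. The proof of Theorem \ref{closed} suggests that each aspherical summand may expand or contract independently of the others.

\begin{conj}
If $N$ has $a$ aspherical summands, then $\mathcal I(N)$ has exactly $2^a$ path components.
\end{conj}

We now outline the proofs. The starting point is taken from the work of Bryden, Khuri, and Sormani \cite{BKS} on stability of the spacetime positive mass theorem. They view $(M,g)$ as the graph $t=f$ in the static spacetime $-dt^2+\gamma$, with second fundamental form $h$, and treat $k-h$ as the error of this embedding. Here the embedding is used to produce a homotopy. In Section \ref{sec3} the full vector $(\mu,J)$ is written in the static frame. Its time component is the Schoen--Yau identity \cite{SchoenYau}, which was extended to a general lapse by Bray and Khuri \cite{BrayKhuri}. Equation \eqref{jang} is solved in Section \ref{sec4}. In Section \ref{sec5} the graph is flattened by passing to the spacetimes $-V^{-1}dt^2+V\gamma$ and letting $V$ run from $1$ to $\infty$. The central observation is that the dominant energy condition persists if $V$ solves a scalar equation in divergence form. This proves Theorem \ref{flatten}.

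As $\tau\to0$, the regions in which $\beta$ has opposite signs become separated by long cylindrical necks. In Section \ref{sec6} we make $|\beta|$ very large away from the necks, using the Riccati profile familiar from Gromov's band inequalities \cite{Gromov}. The metric may then be changed at will away from the necks, which leads to Theorem \ref{closed}. Section \ref{sec7} passes from closed to asymptotically flat data, by a compactification in the spirit of Lohkamp \cite{Lohkamp}. The resulting path contains matter, and in Section \ref{sec8} this is traded for high-frequency gravitational waves. That mechanism is the one studied by Burnett \cite{Burnett}, Huneau and Luk \cite{HuneauLuk}, and Touati \cite{Touati}; we prove the version for paths that is needed here. Theorem \ref{main} is proven in Section \ref{sec9}.

\section{Examples}\label{sec2}

Two examples explain the form of Theorem \ref{flatten}.

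\begin{example}
Let $(g,k)$ be induced on a spacelike graph $t=f(x)$ in Minkowski space, where $f$ is compactly supported and has a nondegenerate maximum. At that point $R_g=|k|^2-(\Tr k)^2<0$. Thus the path $(g,sk)$ violates the dominant energy condition for every $s\in[0,1)$. On the other hand, the graphs $t=sf$ give a path of vacuum data ending at $(\delta,0)$. The metric must therefore move together with $k$, and it should move towards $g+df^2$.
\end{example}

\begin{example}
Let $g$ be a flat metric on $T^3$ and let $k=\lambda g$ with $\lambda\neq0$ constant. These data lie in $\mathcal I(T^3)$, which contains no data with $k=0$ because $T^3$ does not admit positive scalar curvature. The solution of \eqref{jang} is constant, with $\beta=3\lambda$. Hence the umbilic term in Theorem \ref{flatten} cannot be dropped, and its sign records whether the data expand or contract.
\end{example}

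\section{Graphs in Static Spacetimes}\label{sec3}

Fix a metric $\gamma$ on $N$ and a function $f$ whose gradient $p$ satisfies $|p|<1$. In this section and in Section \ref{sec5}, norms, traces and differential operators refer to $\gamma$ unless marked otherwise. Given a function $U\leq0$, write
\begin{equation}
\ve=e^{2U},\qquad V=\ve^{-1},\qquad u=\nabla U,\qquad \omega=\sqrt{1-\ve^2|p|^2}.
\end{equation}
The graph $t=f$ in the spacetime $\mathbf g=-\ve\,dt^2+V\gamma$ is spacelike, with induced metric $g=V\gamma-\ve\,df^2$. Let $\mathbf n$ be its future unit normal and $h$ its second fundamental form. A symmetric tensor $S^{ij}$ determines a symmetric tensor $\sigma_{ij}$ by
\begin{equation}\label{defS}
\sigma^{ij}-(\Tr_g\sigma)g^{ij}=\omega^{-1}\ve^{5/2}S^{ij},
\end{equation}
where indices on the left are raised with $g$. We denote the initial data $(g,h+\sigma)$ by $\mathbf d(U,S)$.

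At each point choose a $\gamma$-orthonormal frame with $p=|p|e_1$. The part of a vector orthogonal to $e_1$ is marked by $\perp$. Let $S_\perp=(S_{12},S_{13})$, let $\mathring S$ be the trace-free part of the restriction of $S$ to $e_1^\perp$, and set
\begin{equation}\label{defQ}
2Q_\ve(S)=S_{11}(S_{22}+S_{33})-\tfrac12\omega^2S_{11}^2-2|S_\perp|^2-\omega^{-2}|\mathring S|^2.
\end{equation}

\begin{prop}\label{frame}
Let $G_\gamma$ be the Einstein tensor of $\gamma$, and define
\begin{align}
E&=\tfrac12R_\gamma+\dv(2u-\ve^2Sp)-|u|^2+\ve^2Q_\ve(S),\label{E}\\
P&=-G_\gamma p-\dv S+\left(2\langle u,p\rangle-\Tr S-\ve^2S(p,p)\right)u+\left(\ve^2Q_\ve(S)-|u|^2\right)p.\label{P}
\end{align}
Then $\mathbf d(U,S)$ satisfies the strict dominant energy condition if and only if $E>\ve|P|$. If $U\equiv0$ and this condition holds, then $E\geq\mu-|J|_g$.
\end{prop}

\begin{proof}
Let $e_0=\ve^{-1/2}\partial_t$. The graph has tangent vectors $X_j=\partial_j+\ve^{1/2}f_je_0$, and
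\[
\omega\mathbf n=e_0+\ve^{3/2}p,\qquad dV_g=\omega\ve^{-3/2}dV_\gamma .
\]
Write $\Pi^{ij}$ for the tensor in \eqref{defS}, and regard $J$ as a tangent vector to the graph. By the Gauss and Codazzi equations, the densities of $(g,h)$ satisfy $\mu_h\mathbf n-J_h=-\mathbf G(\mathbf n)^\sharp$, where $\mathbf G$ is the Einstein tensor of $\mathbf g$. Adding $\sigma$ changes $J$ by $\dv_g\Pi$, and changes $\mu$ by
\[
-\langle h,\Pi\rangle_g+\tfrac12\left((\Tr_g\sigma)^2-|\sigma|_g^2\right)=-\langle h,\Pi\rangle_g+\ve^3Q_\ve(S).
\]
The last equality follows by writing $(\Tr_g\sigma)^2-|\sigma|_g^2=\frac12(\Tr_g\Pi)^2-|\Pi|_g^2$ and using $g=V\operatorname{diag}(\omega^2,1,1)$ in our frame. Let $D$ be the spacetime connection along the graph, coupled to that of $g$. Since $D_j(\Pi^{jk}X_k)=\dv_g\Pi+\langle h,\Pi\rangle_g\mathbf n$, we obtain
\begin{equation}\label{vector}
\mu\mathbf n-J=-\mathbf G(\mathbf n)^\sharp-D_j(\Pi^{jk}X_k)+\ve^3Q_\ve(S)\mathbf n.
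\end{equation}

The static metric $\mathbf g$ has $\mathbf G(e_0,\partial_i)=0$ and
\[
\mathbf G(e_0,e_0)=\ve\left(\tfrac12R_\gamma+2\Delta U-|u|^2\right),\qquad
\mathbf G_{ij}=(G_\gamma)_{ij}-2U_iU_j+|u|^2\gamma_{ij}.
\]
Along $X_j$, the derivative of $e_0$ is $\ve^{3/2}f_ju$, and that of $\partial_k$ is $\nabla^{V\gamma}_j\partial_k+\ve^{1/2}f_jU_ke_0$. Moreover $\dv_{V\gamma}(\ve^{5/2}S)=\ve^{5/2}(\dv S+(\Tr S)u)$. Therefore
\[
\omega D_j(\Pi^{jk}X_k)=\ve\dv(\ve^2Sp)\,e_0+\ve^{5/2}\left(\dv S+(\Tr S)u+\ve^2S(p,p)u\right).
\]
Substituting into \eqref{vector} gives
\begin{equation}
\omega(\mu\mathbf n-J)=\ve E\,e_0+\ve^{5/2}P.
\end{equation}
The left side is future timelike exactly when $\mu>|J|_g$, and the right side exactly when $E>\ve|P|$. If $U\equiv0$, the time component reads $E=\mu-\omega\langle J,df\rangle_g$, and $\omega|df|_g=|p|<1$.
\end{proof}

\section{The Regularized Jang Equation}\label{sec4}

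Let $(g,k)$ be initial data on $N$. We regard the graph of $f$ as a hypersurface of the product $(N\times\R,g+dz^2)$, with induced metric $\gamma$. Let $\nu$ be its upward unit normal and $v=\langle\nu,\partial_z\rangle=(1+|\nabla f|_g^2)^{-1/2}$. With $H=\dv_g(v\nabla^gf)$ the mean curvature, \eqref{jang} becomes
\begin{equation}\label{jang2}
H=\Tr_gk-k(\nu,\nu)+\tau fv.
\end{equation}
This differs from the regularization of \cite{SchoenYau} by the factor $v$ in the last term, which is essential in Section \ref{sec5}.

\subsection{Existence of Solutions}

\begin{prop}\label{exist}
For each $\tau>0$ there is a smooth solution of \eqref{jang}, and $|\tau f|\leq\max|\Tr_gk|$.
\end{prop}

\begin{proof}
We use the continuity method with $k$ replaced by $sk$, $s\in[0,1]$, starting from $f=0$. The linearization of \eqref{jang} is invertible because $\tau>0$. Evaluating at the extrema of $f$ gives the stated bound, so $H$ is bounded. By standard quasilinear theory it remains to bound $v$ from below, which we do as in \cite{Korevaar}.

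On the graph, with second fundamental form $A$ and all derivatives taken in $\gamma$,
\[
\Delta v+\left(|A|^2+\operatorname{Ric}(\nu,\nu)\right)v=-\langle\nabla H,\nabla f\rangle,\qquad\Delta f=Hv.
\]
The vector $\nabla f$ equals $\partial_z-v\nu$, and the derivative of $\nu$ in this direction is $\nabla v$. Differentiating \eqref{jang2} thus yields $\Delta v\leq C(v+|\nabla v|)$. At a minimum of $\log v-Kf$ we have $\nabla\log v=K\nabla f$, and so
\[
0\leq\Delta(\log v-Kf)\leq C+CK-K^2(1-v^2).
\]
For large $K$ this forces $v\geq\frac12$ at that point. Hence $v\geq\frac12e^{-K\operatorname{osc}f}$ everywhere.
\end{proof}

\subsection{Cylindrical Necks}

The next lemma is a form of the blow-up analysis of \cite{SchoenYau}.

\begin{lem}\label{necks}
Let $f_j$ solve \eqref{jang} with $\tau_j=j^{-3}$. There are numbers $z_j$ with $\tau_jz_j\to0$ such that a subsequence of the graphs of $f_j-z_j$ converges smoothly on compact sets, with multiplicity one, to $\Sigma\times\R$. Here $\Sigma\subset N$ is a closed embedded two-sided surface, possibly disconnected or empty.
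\end{lem}

\begin{proof}
Among the $j$ numbers $2j,4j,\dots,2j^2$ choose $z_j$ so that
\begin{equation}\label{smallvol}
\vol_g\{|f_j-z_j|<j\}\leq j^{-1}\vol_g(N).
\end{equation}
The graphs have uniformly bounded mean curvature, so they are almost minimizing boundaries with uniform constants; see \cite{Eichmair}. As the ambient dimension is four, the compactness and regularity theorems for such boundaries give subconvergence in $C^{1,\alpha}_{loc}$, with multiplicity one, to an embedded boundary. By \eqref{jang2} and Schauder estimates the convergence is smooth. The left side of \eqref{smallvol} is the integral of $\langle\nu,\partial_z\rangle$ over the part of the translated graph where $|z|<j$. Thus $\partial_z$ is tangent to the limit, which is therefore a cylinder.
\end{proof}

\section{Flattening the Graph}\label{sec5}

Let $(g,k)$, $\delta_0$ and $\tau$ be as in Theorem \ref{flatten}, and let $f$ be given by Proposition \ref{exist}. For $\gamma=g+df^2$ we have $|p|<1$, and $g$ is the metric induced on the graph $t=f$ in $-dt^2+\gamma$. Here $\omega=v$ and $h=v\nabla_g^2f$. Taking $\sigma=k-h$ in \eqref{defS} defines $S_0$ with $(g,k)=\mathbf d(0,S_0)$. Let $E_0$ and $P_0$ be the corresponding quantities from Proposition \ref{frame}, so that
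\begin{equation}\label{start}
E_0>|P_0|,\qquad E_0\geq\delta_0.
\end{equation}

Equation \eqref{jang} states that $\Tr\sigma=v\beta$. On the other hand \eqref{defS} gives
\[
(S_0)_{11}=-v^{-1}(\sigma_{22}+\sigma_{33}),\qquad
(S_0)_{22}+(S_0)_{33}=-v(\sigma_{22}+\sigma_{33})-2v^{-1}\sigma_{11}.
\]
Since $1+|p|^2=2-v^2$, it follows that
\begin{equation}\label{trace}
\Tr S_0+S_0(p,p)=-2\beta.
\end{equation}
Note also that $|\nabla\beta|\leq\tau$.

\subsection{The Deformation}

For a function $V=e^{-2U}\geq1$, to be chosen below, consider the data $\mathbf d(U,S)$ with
\begin{equation}\label{ansatz}
S=S_0-(V-1)\beta\gamma^{-1}.
\end{equation}
Define
\[
\Xi=S_0p-\ve^2Sp,\qquad Z=2u+\Xi,\qquad \Gamma=\ve^2Q_\ve(S)-Q_1(S_0).
\]
Subtract the formulas \eqref{E} and \eqref{P} for the two data sets. Using \eqref{trace} and $\nabla V=-2Vu$, we find
\begin{align}
E&=E_0+\dv Z+\Gamma-|u|^2,\label{E2}\\
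P&=P_0+(\Gamma-|u|^2)p+\langle Z,p\rangle u+(V-1)(\nabla\beta+\beta u).\label{P2}
\end{align}
We will arrange that $\dv Z=2\langle Z,u\rangle$. The reason is the following pointwise inequality.

\begin{lem}\label{algebra}
Let $w$ be a vector with $|w|\leq\ve$, and set $\vs=\langle p,w\rangle$. Then
\begin{equation}\label{key}
2\langle Z,u\rangle+(1-\vs)(\Gamma-|u|^2)-\langle Z,p\rangle\langle u,w\rangle\geq|u|^2+\tfrac14(1-\ve)^2\beta^2.
\end{equation}
\end{lem}

\begin{proof}
Let $a=(S_0)_{11}$. The tensors $S$ and $S_0$ have the same parts $S_\perp$ and $\mathring S$. By \eqref{trace} and \eqref{ansatz},
\[
S_{11}=a-(V-1)\beta,\qquad S_{22}+S_{33}=-(1+|p|^2)a-2V\beta,
\]
and the same formulas with $V=1$ hold for $S_0$. Moreover
\[
\Xi_1=|p|(1-\ve)\left((1+\ve)a+\ve\beta\right),\qquad\Xi_\perp=|p|(1-\ve^2)S_\perp.
\]
Inserting these into \eqref{defQ} produces
\[
\Gamma=\Gamma_1+\tfrac14\Xi_1^2+(1-\ve^2)|S_\perp|^2+\tfrac12\left(v^{-2}-\ve^2\omega^{-2}\right)|\mathring S|^2,
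\]
where
\begin{align*}
4\Gamma_1&=(1-\ve)\left[3(1+\ve)a^2+4(1+\ve)a\beta+(3+\ve)\beta^2\right]\\
&=(1-\ve)\left[\left((1+\ve)a+\ve\beta\right)^2+\beta^2+(1+\ve)(2-\ve)(a+\beta)^2\right].
\end{align*}
The coefficient of $|\mathring S|^2$ is nonnegative since $\omega\geq v$. Because $|\vs|<1$, $1-\vs\geq1-\ve$ and $1-\vs^2\geq1-\ve^2$, we conclude that
\begin{equation}\label{gain}
(1-\vs)\Gamma\geq\frac{2-\vs}{4}\,\Xi_1^2+\frac{|\Xi_\perp|^2}{1+\vs}+\frac14(1-\ve)^2\beta^2.
\end{equation}

Set $\tilde w=|p|w$. Then $\tilde w_1=\vs$, $|\tilde w_\perp|^2\leq1-\vs^2$, and $\langle Z,p\rangle\langle u,w\rangle=Z_1\langle u,\tilde w\rangle$. By \eqref{gain}, the difference of the two sides of \eqref{key} is at least $I_1+I_\perp$, where
\[
I_1=(2-\vs)\left(Z_1u_1-u_1^2+\tfrac14\Xi_1^2\right)=\tfrac14(2-\vs)Z_1^2
\]
and
\begin{align*}
I_\perp&=(2+\vs)|u_\perp|^2+2\langle\Xi_\perp,u_\perp\rangle+\frac{|\Xi_\perp|^2}{1+\vs}-Z_1\langle u_\perp,\tilde w_\perp\rangle\\
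&\geq|u_\perp|^2-Z_1\langle u_\perp,\tilde w_\perp\rangle\geq-\tfrac14(1-\vs^2)Z_1^2.
\end{align*}
Thus $I_1+I_\perp\geq\frac14(1-\vs+\vs^2)Z_1^2\geq0$.
\end{proof}

\subsection{The Equation for the Lapse}

The condition $\dv Z=2\langle Z,u\rangle$ is equivalent to $\dv(VZ)=0$. With $B_0=S_0p$ and $B_1=S_0p+\beta p$, it reads
\begin{equation}\label{lapse}
\Delta V=\dv\left((V-1)(B_0+V^{-1}B_1)\right).
\end{equation}

\begin{lem}\label{lapselem}
There is a smooth family of positive functions $\zeta_s$, $s\in[0,1]$, such that $V_s=1+\frac{s}{1-s}\zeta_s$ solves \eqref{lapse} for $s\in[0,1)$.
\end{lem}

\begin{proof}
It suffices to solve, for $\zeta>0$ with mean value one,
\begin{equation}\label{zeta}
\Delta\zeta=\dv\left(\zeta B_0+\frac{(1-s)\zeta}{1-s+s\zeta}B_1\right),\qquad s\in[0,1].
\end{equation}
For any smooth vector field $B$, the operator $\zeta\mapsto\Delta\zeta-\dv(\zeta B)$ is the adjoint of $\Delta+\langle B,\nabla\cdot\rangle$. By the maximum principle and the Krein--Rutman theorem, its kernel is spanned by a positive function and its range consists of the functions of mean zero. This solves \eqref{zeta} at $s=0$. The linearization of \eqref{zeta} has the same form, so it is an isomorphism between H\"older spaces of functions of mean zero.

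A positive solution of \eqref{zeta} lies in the kernel of such an operator with $|B|\leq|B_0|+|B_1|$. The Harnack inequality then gives $C^{-1}\leq\zeta\leq C$ uniformly in $s$, and elliptic estimates bound all derivatives. The implicit function theorem therefore continues the solution smoothly to $s=1$.
\end{proof}

\subsection{Proof of Theorem \ref{flatten}}

Take $V=V_s$ in \eqref{ansatz}. At $s=0$ we recover $(g,k)$. For $|w|\leq\ve$ we have
\[
(V-1)|\beta\langle u,w\rangle|\leq(1-\ve)|\beta||u|\leq|u|^2+\tfrac14(1-\ve)^2\beta^2,\qquad
(V-1)|\langle\nabla\beta,w\rangle|\leq(1-\ve)\tau.
\]
Combining this with \eqref{E2}, \eqref{P2} and Lemma \ref{algebra} gives $E-\langle P,w\rangle\geq E_0-\ve|P_0|-(1-\ve)\tau$. Hence by \eqref{start}
\begin{equation}
E-\ve|P|\geq\ve(E_0-|P_0|)+(1-\ve)(\delta_0-\tau)>0.
\end{equation}
By Proposition \ref{frame}, the data $(g_s,k_s)=\mathbf d(U,S)$ lie in $\mathcal I(N)$ for $s<1$. So do the rescaled data $\left((1-s)g_s,\sqrt{1-s}\,k_s\right)$.

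Let $s\to1$ and put $\psi=\sqrt{\zeta_1}$. Then, smoothly,
\[
(1-s)V\to\psi^2,\qquad\ve\to0,\qquad\ve S\to-\beta\gamma^{-1},\qquad u\to-\nabla\log\psi.
\]
In the time coordinate $t'=(1-s)t$, the rescaled spacetimes converge to $-\psi^{-2}dt'^2+\psi^2\gamma$, and the graphs converge to the totally geodesic slice $t'=0$. By \eqref{defS}, the rescaled data therefore converge smoothly to $(\psi^2\gamma,\frac12\beta\psi\gamma)$.

Lemma \ref{algebra} with $w=0$ gives $E\geq\delta_0+|u|^2+\frac14(1-\ve)^2\beta^2$. In the limit, \eqref{E} turns this into
\[
\tfrac12R_\gamma-2\Delta\log\psi-2|\nabla\log\psi|^2+\tfrac12\beta^2\geq\delta_0,
\]
which is \eqref{spectral}.

Finally, write $\mathcal R(\gamma,\psi)=R_\gamma-4\psi^{-1}\Delta\psi$. For arbitrary $\gamma$, $\psi>0$ and $\beta$, the data $(\psi^2\gamma,\frac12\beta\psi\gamma)$ satisfy
\begin{align}\label{umbilic}
\begin{split}
2\psi^2(\mu-|J|)&=\mathcal R(\gamma,\psi)+2|\nabla\log\psi|^2+\tfrac32\beta^2-2|\nabla\beta-\beta\nabla\log\psi|\\
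&\geq\mathcal R(\gamma,\psi)+\beta^2-2|\nabla\beta|.
\end{split}
\end{align}
In our case this is at least $2(\delta_0-\tau)>0$, so the endpoint also lies in $\mathcal I(N)$. \qed

\section{Proof of Theorem \ref{closed}}\label{sec6}

Let $\mathcal W$ be the set of triples $(\gamma,\psi,\beta)$ with $\psi>0$ and
\begin{equation}\label{W}
\mathcal R(\gamma,\psi)+\beta^2>2|\nabla\beta|_\gamma.
\end{equation}
By \eqref{umbilic}, paths in $\mathcal W$ yield paths in $\mathcal I(N)$. A triple in $\mathcal W$ with $\beta\geq0$ yields data in $\mathcal C_+$. Indeed, we may add a large constant to $\beta$ and then deform linearly to a triple in which $\psi$ and $\beta$ are constant. Similarly, $\beta\leq0$ yields data in $\mathcal C_-$.

Fix $(g,k)\in\mathcal I(N)$, and apply Theorem \ref{flatten} along the sequence of Lemma \ref{necks}. We obtain triples $(\gamma_j,\psi_j,\beta_j)$ representing the component of $(g,k)$. Let $t=z_j-f_j$, so that $\beta_j=\tau_jt-\tau_jz_j$ and $|\nabla t|_{\gamma_j}<1$. For each fixed $L$ and large $j$, the region $\{|t|\leq L\}$ is identified with $\Sigma\times[-L,L]$. On it $\gamma_j\to g_\Sigma+dt^2$ and $\beta_j\to0$ smoothly.

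\subsection{A Model Metric}

Inequality \eqref{spectral} implies
\[
\int_N\left(4|\nabla\phi|^2+(R_{\gamma_j}+\beta_j^2-2\delta_0)\phi^2\right)dV_{\gamma_j}\geq0
\]
for all $\phi$. Pass to the limit on the cylinder, and use test functions which vary slowly in $t$. This shows that the first eigenvalue $\lambda_1$ of $-4\Delta+R$ on each component of $(\Sigma,g_\Sigma)$ is at least $2\delta_0$. By the Gauss--Bonnet theorem, each component is a sphere.

Call the components of $N\setminus\Sigma$ \textit{pieces}, and call a piece \textit{positive} if the closed manifold obtained by capping it with balls admits positive scalar curvature. For large $j$ the pieces correspond to the components of $\{t\neq0\}$.

\begin{lem}\label{model}
There is $\eta\in(0,\delta_0/2)$ with the following property. For each $L>0$ and all large $j$, there are a metric $\gamma'$ and a function $\psi'>0$ on $N$ such that $\gamma'=\gamma_j$ on $\{|t|\leq L\}$, and $\mathcal R(\gamma',\psi')>\eta$ on $\{|t|\leq L\}$ and on every positive piece.
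\end{lem}

\begin{proof}
The metrics on $S^2$ with $\lambda_1>0$ form a path-connected set, by the argument of Mantoulidis and Schoen \cite{MantoulidisSchoen}. Namely, write such a metric as $e^{2\phi}g_*$ with $g_*$ round. The quadratic form of $-4\Delta+R$ for $e^{2s\phi}g_*$ is affine in $s$, and so is positive for $s\in[0,1]$. The round metrics form a connected set by Smale's theorem \cite{Smale}.

By the construction of Gromov and Lawson \cite{GL1}, each positive piece has a metric of positive scalar curvature with round product collars. Attach to each boundary sphere a cylinder $dt^2+g_t$, in which $g_t$ moves slowly from the round metric to $g_\Sigma$ through metrics with $\lambda_1>0$, and is constant near both ends. Take $\psi'=1$ on the piece, and on the cylinder let $\psi'$ be a slowly varying positive first eigenfunction of $g_t$, ending at a fixed first eigenfunction $\psi_\Sigma$. On the cylinder $\mathcal R$ is as close as we wish to $\lambda_1(g_t)$. Thus $\mathcal R>2\eta$ on all the extended positive pieces, for some $\eta\in(0,\delta_0/2)$ independent of $L$ and $j$. On the other pieces choose any metric and positive function which equal $g_\Sigma+dt^2$ and $\psi_\Sigma$ near the boundary.

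Reassemble $N$ by inserting the product $\Sigma\times[-L-1,L+1]$, with $\psi'=\psi_\Sigma$. By uniqueness of collars, this product may be identified with the region $\{|t|\leq L+1\}$. Replace the product metric by $\gamma_j$ on $\{|t|\leq L\}$, interpolating on $\{L\leq|t|\leq L+1\}$. For large $j$ this changes $\mathcal R$ by less than $\eta$.
\end{proof}

\subsection{Deforming to the Model}

Let $T(s)=\sqrt\eta\tan(\sqrt\eta\,s/2)$, so that $2T'=\eta+T^2$, and let $L=2\pi/\sqrt\eta$. Choose an odd function $\chi$ which vanishes near $0$, satisfies $0\leq\chi'\leq1$, and equals $\pi/\sqrt\eta$ on $[L,\infty)$. For $|a|<1$ define $b_a=T(a\chi(t))$. Then
\begin{equation}\label{riccati}
b_a^2-2|\nabla b_a|_{\gamma_j}\geq-\eta.
\end{equation}
Outside $\{|t|\leq L\}$ the function $b_a$ is locally constant, and $|b_a|\to\infty$ there as $a\to1$. Fix a large $j$, take $(\gamma',\psi')$ from Lemma \ref{model}, and then fix $a_0$ close to $1$. We deform $(\gamma_j,\psi_j,\beta_j)$ within $\mathcal W$ in four steps.

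\textit{Step 1.} Add a constant to move $\beta_j$ to $\tau_jt$. Since $\tau_jz_j\to0$ and $\beta_j$ is uniformly bounded, $\mathcal R+\beta^2\geq\frac32\delta_0$ throughout, while $|\nabla\beta|\leq\tau_j$.

\textit{Step 2.} Move along $\beta=\tau_jt+b_a$ for $0\leq a\leq a_0$. The two summands have the same sign, so \eqref{riccati} gives $\mathcal R+\beta^2-2|\nabla\beta|\geq\frac32\delta_0-\eta-2\tau_j>0$. Then scale the summand $\tau_jt$ down to zero. This preserves \eqref{W} on $\{|t|\leq L\}$ because $\mathcal R>\delta_0$ there. It does so elsewhere because $|b_{a_0}|\geq\max|\tau_jt|$.

\textit{Step 3.} Keeping $\beta=b_{a_0}$, interpolate linearly from $(\gamma_j,\psi_j)$ to $(\gamma',\psi')$. On $\{|t|\leq L\}$ the metric does not change, and the condition $\mathcal R>\eta$ is a linear inequality for $\psi$ which holds at both ends. Thus \eqref{W} follows from \eqref{riccati}. Elsewhere $\mathcal R$ is bounded below independently of $a_0$, while $\beta$ is locally constant and as large as we wish.

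\textit{Step 4.} As $\chi$ vanishes near $0$, the parameter $a$ may be varied separately on each piece. On a positive piece we have $\mathcal R(\gamma',\psi')>\eta$, so there $a$ may be moved to $0$.

We arrive at a triple in $\mathcal W$ for which $\beta$ vanishes on the positive pieces, and does not change sign on any of the others. Now $N$ is the connected sum of the capped pieces and copies of $S^1\times S^2$. A closed orientable 3-manifold admits positive scalar curvature if and only if its prime decomposition has no aspherical summand \cite{GL1,GL2,Perelman}. By uniqueness of the prime decomposition, under the first hypothesis of Theorem \ref{closed} at most one piece fails to be positive. Hence $\beta\geq0$ or $\beta\leq0$ on all of $N$, and $(g,k)\in\mathcal C_+\cup\mathcal C_-$.

If $N$ has a metric $g_0$ of positive scalar curvature, then it has no aspherical summand, and the path $(g_0,\lambda g_0)$, $\lambda\in\R$, shows that $\mathcal C_+=\mathcal C_-$. \qed

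\smallskip
When $N=S^3$, every capped piece is a 3-sphere by Alexander's theorem, so Ricci flow is not needed.

\section{From Closed to Asymptotically Flat Data}\label{sec7}

A path of data on $M$ will be called \textit{admissible} if it satisfies the dominant energy condition, is continuous in $C^\infty_{loc}$, and is bounded in $\mathcal A_{1/2}$.

\begin{prop}\label{admissible}
Under the hypotheses of Theorem \ref{main}, any two elements of $\mathcal V_q$ are joined by an admissible path.
\end{prop}

\begin{proof}
As in \cite{LLU}, we use that the conformally changed data $(\phi^4g,\phi^2k)$ have densities satisfying
\begin{equation}\label{conformal}
\phi^4(\tilde\mu-|\tilde J|)\geq\mu-|J|-4\phi^{-1}\left(\Delta_g\phi+|k||\nabla\phi|\right).
\end{equation}
Call $\phi$ a supersolution if $\Delta_g\phi+|k||\nabla\phi|\leq0$. Sums of supersolutions are supersolutions.

\textit{Step 1: the end.} Let $(g,k)\in\mathcal V_q$. For large $R$, the function $|x|^{-1/2}$ is a strict supersolution on $\{|x|\geq R\}$, with margin at least $\frac18|x|^{-5/2}$. Composing it with a concave nondecreasing function gives a supersolution $\phi_1$ on $M$ which is constant outside $\{|x|>R\}$ and equals $|x|^{-1/2}$ for $|x|\geq2R$. Choose a function $\rho$ with no critical points on $M\setminus\{|x|>3R\}$, for instance by moving the critical points of a Morse function on $N$ into the end. For large $K$, the function $-e^{K\rho}$ is a strict supersolution on that set. Cutting it off in $\{3R\leq|x|\leq4R\}$ and adding a large multiple of $\phi_1$ gives a strict supersolution $\phi_2$ on $M$.

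Deform by the factors $1+s\phi_2$ up to a small $s>0$. By \eqref{conformal} the energy condition becomes strict, with margin $c|x|^{-5/2}$ in the end. Keeping this factor, interpolate $(g,k)$ linearly to its cutoff at a very large radius, beyond which it equals $(\delta,0)$. The error is $O(|x|^{-2-q})$, and is absorbed since $q>\frac12$. We have reached strict data which, for $|y|\leq y_0$, have the form
\begin{equation}\label{profile}
\left(\varphi(|y|)^4\delta,\,0\right),\qquad\varphi(\ell)=1+c\sqrt\ell,
\end{equation}
where $\delta$ is the Euclidean metric in the $x$ coordinates.

\textit{Step 2: compactification.} Data of the form \eqref{profile} with any positive profile $\varphi$ satisfy the strict energy condition exactly when $\varphi''<0$. Choose a profile $\bar\varphi$ with $\bar\varphi''<0$ on $(0,y_0]$ which equals $\varphi$ near $y_0$, and which is a large multiple of $\ell(1+\ell^2)^{-1/2}$ near $0$. The resulting metric is round near $o$, so we obtain an element of $\mathcal I(N)$.

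Do this for both of the given vacuum data. By Theorem \ref{closed}, the results are joined by a path $(g_s,k_s)$ in $\mathcal I(N)$. We may assume that $g_s(o)$ is a multiple of the identity matrix in the $y$ coordinates. To arrange this, pull back by the time-one flow of a cutoff of the vector field $A_sy$, where $A_s$ is the trace-free part of $-\frac12\log g_s(o)$. This leaves the endpoints unchanged.

\textit{Step 3: reopening the end.} Let $\chi(|y|)$ be a cutoff equal to $1$ near $o$ and supported very close to $o$, and set
\[
\phi=1+\epsilon\chi\left(|y|^{-1}+|y|^{-1/2}\right).
\]
Uniformly in $s$ we have $\Delta_{g_s}|y|^{-1}=O(|y|^{-2})$ and $\Delta_{g_s}|y|^{-1/2}\leq-c|y|^{-5/2}$ near $o$. Thus $\phi$ is a supersolution where $\chi=1$. For small $\epsilon$, \eqref{conformal} shows that $(\phi^4g_s,\phi^2k_s)$ satisfies the strict energy condition on all of $M$. In the $x$ coordinates these data decay with order $\frac12$ to $(c_s\delta,0)$, for constants $c_s>0$.

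At each endpoint the new data agree with those of Step 1 outside $\{|y|<y_0\}$. Inside they have the form \eqref{profile}, with the strictly concave profile $\phi\bar\varphi$. Linear interpolation of the profiles joins the two. Finally, concatenate all of these paths and normalize the asymptotic constants by the scaling $(c^{-1}g,c^{-1/2}k)$.
\end{proof}

\section{Removing the Matter}\label{sec8}

\begin{prop}\label{vacuum}
Let $\frac12<q\leq1$. If two elements of $\mathcal V_q$ are joined by an admissible path $\mathbf d_s=(g_s,k_s)$, $s\in[0,1]$, then they are joined by a continuous path in $\mathcal V_q$.
\end{prop}

\subsection{The Constraint Map}

Let $r\geq1$ be a smooth function equal to $|x|$ near infinity, and let $\kappa=\frac18$. We use the weighted Sobolev spaces of \cite{Bartnik1}, in which the subscript is the rate of growth. Describe data by $g$ and the tensor density $\pi^{ab}=(k^{ab}-(\Tr_gk)g^{ab})dV_g$, with the norm of $W^{1,4}_{-\kappa}\times L^4_{-1-\kappa}$. Let $\mathcal Y$ be the dual of the space $W^{1,4/3}_{\kappa-1}$ of pairs $(F,X)$, where $F$ is a function and $X$ is a vector field. The constraint map is
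\[
\langle\Phi(g,\pi),(F,X)\rangle=\int_M(F\mu+J(X))\,dV_g.
\]
In coordinates, after one integration by parts, the integrand has the form
\begin{equation}\label{weak}
\partial F*\partial g+F\,(\partial g*\partial g+\pi*\pi)-\tfrac12\pi^{ab}(\mathcal L_Xg)_{ab},
\end{equation}
where $*$ denotes contractions with coefficients depending smoothly on $g$. By the Sobolev inequality, $\Phi$ is a smooth map into $\mathcal Y$. Its first two derivatives are bounded on bounded sets of data with uniformly positive metrics.

Following Corvino and Schoen \cite{CorvinoSchoen}, we will correct the data by conformal factors, vector fields, and finitely many compactly supported tensors. Given a smooth reference metric $\hat g$, let $\mathcal DY$ be the tensor $\mathcal L_Y\hat g-(\dv_{\hat g}Y)\hat g$, converted into a contravariant density using $\hat g$. A computation gives
\begin{equation}\label{linear}
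\langle D\Phi_{(g,\pi)}(2\phi g,\mathcal DY),(F,X)\rangle=\langle K(\phi,Y),(F,X)\rangle+\langle\Phi(g,\pi),(\phi F,2\phi X)\rangle,
\end{equation}
where $\langle K(\phi,Y),(F,X)\rangle$ is the integral of
\begin{equation}\label{K}
2\langle\nabla\phi,\nabla F\rangle_gdV_g+2\pi(d\phi,X^\flat)-(\Tr_g\pi)X(\phi)-(\mathcal DY)^{ab}\left(\tfrac12\mathcal L_Xg+Fk\right)_{ab}.
\end{equation}
Let $K_s:W^{1,4}_{-\kappa}\to\mathcal Y$ be this operator for the data $\mathbf d_s$, with $\hat g=g_s$. Its principal part is $(-2\Delta\phi,\Delta Y)$. As $0<\kappa<1$, it is Fredholm by the standard weighted theory \cite{Bartnik1,LockhartMcOwen}. It depends continuously on $s$ in operator norm.

\subsection{Approximate Solutions}

\begin{lem}\label{waves}
There are continuous paths $\mathbf d_{s,j}=(g_{s,j},k_{s,j})$ in $\mathcal A_q$, with the same endpoints as $\mathbf d_s$, which equal $(1-s)\mathbf d_0+s\mathbf d_1$ for $r\geq2j$. Together with suitable reference metrics, they have the following properties as $j\to\infty$, uniformly in $s$.
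\begin{enumerate}
\item $g_{s,j}\to g_s$ uniformly, $k_{s,j}\to k_s$ weakly on compact sets, and, with derivatives taken in a fixed connection which is Euclidean in the end, $|\partial g_{s,j}|+|k_{s,j}|\leq Cr^{-5/4}$.
\item $\Phi(\mathbf d_{s,j})\to0$ in $\mathcal Y$.
\item The operators $K_{s,j}$ of $\mathbf d_{s,j}$ converge to $K_s$ in operator norm.
\end{enumerate}
\end{lem}

\begin{proof}
Use a cutoff on $\{j\leq r\leq2j\}$ to pass from $\mathbf d_s$ to $(1-s)\mathbf d_0+s\mathbf d_1$, and call the result $(\hat g,\hat k)$. We take $\hat g$ as the reference metric. These data are bounded in $\mathcal A_{1/2}$, and their operators converge to $K_s$ in norm. Their densities are $O(r^{-5/2})$, so the part supported in $\{r\geq j/2\}$ tends to zero in $\mathcal Y$. It remains to cancel the rest.

Since $\mu\geq|J|$, at each point we can write
\[
(\mu,J)=\sum_\pm\left(|\xi_\pm|^2,|\xi_\pm|\xi_\pm\right),\qquad|\xi_\pm|^2=\tfrac12(\mu\pm|J|),
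\]
with opposite covectors $\xi_\pm$. Cover $[0,1]\times\{r\leq j\}$ by small coordinate patches with uniformly bounded overlap. On each patch, freeze $\xi_\pm$ at one point and extend them with constant coefficients. On patches meeting $s=0$ or $s=1$, choose the point on that slice, so that $\xi_\pm=0$. Discard the zero covectors. Let $\chi_j$ be a cutoff equal to $1$ for $r\leq j/2$ and to $0$ for $r\geq j$. A partition of unity by squares now gives finitely many covectors $\xi_i$, and smooth functions $a_i(s,x)$ supported in the patches and vanishing at $s=0,1$, with
\begin{equation}\label{decomp}
\Big|\chi_j^2(\mu,J)-\sum_ia_i^2\left(|\xi_i|^2,|\xi_i|\xi_i\right)\Big|\leq j^{-1}r^{-5/2},\qquad\sum_i|a_i||\xi_i|\leq Cr^{-5/4}.
\end{equation}

On each patch choose a smooth symmetric 2-tensor $e_i$ which is trace-free, of unit length, and transverse to $\xi_i$ with respect to $\hat g$. Choose constants $c_i>0$ so widely separated that $c_i\xi_i\neq\pm c_l\xi_l$ on overlaps when $i\neq l$. With $\theta_i=\lambda c_i\,\xi_i\cdot x$ in the coordinates of the patch, add to $(\hat g,\hat k)$ the tensors
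\begin{equation}
\dot g=\sum_i\frac{\sqrt8\,a_i}{\lambda c_i}\,e_i\sin\theta_i,\qquad
\dot k=\sum_i\sqrt2\,a_i|\xi_i|\,e_i\cos\theta_i.
\end{equation}
We fix $j$ and let $\lambda\to\infty$. Property (1) then follows from \eqref{decomp}.

The terms of order $\lambda$ in the constraints involve only divergences and traces of the waves, and so they vanish. Hence the densities stay bounded in $L^\infty$. Their weak limits may be read off from \eqref{weak}, in which products of different waves average to zero. For transverse trace-free waves, the quadratic contribution to $2\mu$ is $-\frac14|\partial\dot g|^2-|\dot k|^2$, and that to $J_a$ is $-\frac12\dot k^{bc}\partial_a\dot g_{bc}$. Thus $(\mu,J)$ changes in the weak limit by $-\sum_ia_i^2(|\xi_i|^2,|\xi_i|\xi_i)$. On a compact set, bounded weak convergence implies convergence in $\mathcal Y$. Together with \eqref{decomp} this gives (2).

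For (3), consider the change in \eqref{K}. Up to terms whose operator norm tends to zero with $\|\dot g\|_{L^\infty}$, it is the integral of
\[
2\dot k(\nabla\phi,X)\,dV_{\hat g}-(\mathcal DY)^{ab}\left(\tfrac12X^c\partial_c\dot g+F\dot k\right)_{ab}.
\]
This is bounded by $C\|(\phi,Y)\|_{W^{1,4}}\|(F,X)\|_{L^{4/3}}$, with norms taken on a compact set. The unit ball of $W^{1,4/3}$ is precompact in $L^{4/3}$ there, so it suffices to consider a fixed smooth pair $(F,X)$. Integrate by parts to remove the derivatives from $\phi$ and $Y$. The terms of order $\lambda$ again involve only divergences and traces, and vanish. What multiplies $(\phi,Y)$ is therefore bounded and weakly null, and tends to zero in the dual of $W^{1,4}$.

All of these limits are uniform in $s$. The lemma follows by taking $\lambda$ sufficiently large for each $j$.
\end{proof}

\subsection{A Uniform Right Inverse}

Given a finite-dimensional space $\mathcal E$ of smooth compactly supported pairs $(g',\pi')$, define for $(\phi,Y)\in W^{1,4}_{-\kappa}$ and $(g',\pi')\in\mathcal E$
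\begin{equation}\label{Psi}
\Psi_{s,j}(\phi,Y,g',\pi')=\Phi\left(e^{2\phi}(g_{s,j}+g'),\;\pi_{s,j}+\mathcal DY+\pi'\right).
\end{equation}

\begin{lem}\label{inverse}
There is a choice of $\mathcal E$ such that, for all large $j$, the operators $D\Psi_{s,j}(0)$ have right inverses which are continuous in $s$ and bounded independently of $s$ and $j$.
\end{lem}

\begin{proof}
Let $\mathcal E_1\subset\mathcal E_2\subset\cdots$ be finite-dimensional spaces whose union is dense among the smooth compactly supported pairs. We claim that for some $\mathcal E=\mathcal E_l$, the adjoints of $D\Psi_{s,j}(0)$ are uniformly bounded below for large $j$. Suppose not. Then there are $j_l\to\infty$, $s_l\to s$, and unit vectors $(F_l,X_l)$ on which the adjoint associated with $\mathcal E_l$ has norm less than $1/l$.

By \eqref{linear} and Lemma \ref{waves}, $K_s^*(F_l,X_l)\to0$. Since $K_s$ is Fredholm, a subsequence converges strongly to a unit vector $(F,X)\in\ker K_s^*$. By elliptic estimates $(F,X)$ is smooth, and
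\[
\Theta:=|(F,X)|+r|\partial(F,X)|=O(r^{\kappa-1}).
\]
Moreover $\langle D\Phi_{\mathbf d_{s_l,j_l}}(g',\pi'),(F,X)\rangle\to0$ for every $(g',\pi')\in\bigcup_l\mathcal E_l$.

Now linearize \eqref{weak} and pass to the limit, using Lemma \ref{waves} (1). The only terms which are nonlinear in $(\partial g_{s,j},\pi_{s,j})$ are quadratic in these quantities and multiplied by $Fg'$. After passing to a subsequence, their weak limit differs from the corresponding expression for $\mathbf d_s$ by $F\langle\mathcal Z,g'\rangle$, where $|\mathcal Z|\leq Cr^{-5/2}$. The variations $\pi'$ and $g'$ therefore give, respectively,
\[
\mathcal L_Xg_s=-2Fk_s,\qquad|\nabla^2F-(\Delta F)g_s|\leq Cr^{-5/2}\Theta.
\]
Differentiating the first equation expresses $\nabla^2X$ in terms of lower order quantities, as for Killing fields. Hence $|\partial^2(F,X)|\leq Cr^{-5/2}\Theta$. Integrating twice along rays from infinity yields
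\[
\sup_{r\geq R}\Theta\leq CR^{-1/2}\sup_{r\geq R}\Theta,
\]
so $(F,X)$ vanishes near infinity. Gronwall's inequality along curves then shows that it vanishes identically, a contradiction. This proves the claim.

The operators $D\Psi_{s,j}(0)$ are thus surjective with uniformly bounded preimages. Their kernels have a fixed finite dimension, so they have uniformly bounded linear right inverses. For fixed $j$, these extend to nearby $s$ by Neumann series, and may be patched together with a partition of unity in $s$.
\end{proof}

\subsection{Proof of Proposition \ref{vacuum}}

Let $\mathcal Q_{s,j}$ be the right inverses of Lemma \ref{inverse}. The second derivatives of $\Psi_{s,j}$ are uniformly bounded near $0$, and $\Psi_{s,j}(0)\to0$ by Lemma \ref{waves}. For a fixed large $j$, the maps
\[
\Upsilon\mapsto\Upsilon-\Psi_{s,j}(\mathcal Q_{s,j}\Upsilon)
\]
are therefore contractions of a small ball in $\mathcal Y$, uniformly in $s$. The fixed points depend continuously on $s$, and vanish at $s=0,1$ since $\mathbf d_0$ and $\mathbf d_1$ are vacuum. Through \eqref{Psi} they define a path of weak solutions of the vacuum constraints with the required endpoints.

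It remains to check regularity and decay. The pair $(g',\pi')$ varies continuously in $\mathcal E$. The pair $(\phi,Y)$ lies in $W^{1,4}_{-\kappa}$, and solves a semilinear system with smooth coefficients whose principal part consists of Laplacians. The nonlinearity is at most quadratic in first derivatives. Since $4>3$, bootstrapping shows that $(\phi,Y)$ is smooth and continuous in $s$ in $C^\infty_{loc}$, and that it is $O(r^{-\kappa})$ with corresponding decay for all derivatives.

For large $r$ the background is the linear interpolation of two vacuum data sets of order $q$, so its densities are $O(r^{-2-2q})$. If $(\phi,Y)=O(r^{-\kappa'})$, the system therefore gives, in terms of the Euclidean Laplacian,
\[
\Delta(\phi,Y)=O\left(r^{-2-2q}+r^{-2-q-\kappa'}+r^{-2-2\kappa'}\right).
\]
Iterating the weighted estimates for $\Delta$ improves $\kappa'$ to any number less than $1$. As $q>\frac12$, the right side is then $O(r^{-3-c})$ for some $c>0$, uniformly in $s$ and with all derivatives. It is consequently continuous in $s$ in the norms of weight $r^{-3-c/2}$. Hence $(\phi,Y)=O(r^{-1})$, continuously in $s$ in the corresponding norms, and the path is continuous in $\mathcal V_q$. \qed

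\section{Proof of Theorem \ref{main}}\label{sec9}

By Proposition \ref{admissible}, any two elements of $\mathcal V_q$ are joined by an admissible path. By Proposition \ref{vacuum}, they are then joined by a continuous path in $\mathcal V_q$. For the last statement take $N=S^3$, with $y$ a stereographic coordinate, so that $M=\R^3$ and $(\delta,0)\in\mathcal V_q$. \qed

\end{document}
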